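# The uniform oscillation index is not an invariant of the complex singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The uniform oscillation index of a real critical point measures the worst decay of oscillatory integrals under small deformations of the phase. By Varchenko's examples it may differ from the individual index, and the complex oscillation index, given by the minimal exponent, has been the natural candidate for it. We show that this candidate is wrong, and that no invariant of the complex singularity can replace it. In every dimension $n\ge 8$ we construct two real forms of one isolated complex singularity and compute their uniform indices, which are different. The main tool is an inequality that transfers stable real estimates from the elements of a multiplier ideal to the phase. We apply it to the four components of quaternionic multiplication.

## Introduction

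Let $f:(\mathbb R^n,0)\to(\mathbb R,0)$ be a real analytic germ whose complexification has an isolated critical point. For a $C^\infty$ deformation $F(x,s)$ of $f=F(\cdot,0)$ with $s\in\mathbb R^p$, consider the estimate
$$\sup_{s\in S}\Big|\int e^{i\lambda F(x,s)}\varphi(x)\,dx\Big|=O(\lambda^{-\beta})\qquad(\lambda\to+\infty,\ \ \forall\,\varphi\in C_c^\infty(U)).\tag{1}$$
Let $u(f)$ be the supremum of the numbers $\beta$ such that every deformation satisfies (1) on some neighborhood $U\times S$ of the origin. Define $o(f)$ in the same way using only the trivial deformation, so that $u(f)\le o(f)$. Up to sign, these are the *uniform* and the *individual oscillation index*.

Arnold [Ar] conjectured that $u(f)=o(f)$. Uniform estimates of this kind were proved for simple and parabolic singularities in [Du], [CV], and in two variables in [Ka]; see also [PSS]. The conjecture fails for $n\ge3$ by [Va1], because $o(f)$ is not semicontinuous. This left open the problem of expressing $u(f)$ by invariants of the critical point.

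Let $\widetilde\alpha_f$ be the *minimal exponent* of $f$, that is, its smallest spectral number. Up to normalization this is the *complex oscillation index*. It is at most $o(f)$ by [Ma], and it is semicontinuous by [Va2], [St]. It is therefore the natural candidate for $u(f)$; see [AGV, Vol. II, Chs. 6 and 13]. One is led to ask whether
$$u(f)=\widetilde\alpha_f,\tag{2}$$
or at least whether $u(f)$ depends only on the complexification of $f$. We answer both questions in the negative.

**Theorem 1.** *Let $K\ge12$ be even. There is a real polynomial $g(x,y)$ on $\mathbb R^4\times\mathbb R^4$, satisfying $g(x,-y)=g(x,y)$ and having an isolated complex critical point at $0$, such that $g$ and the real polynomial $g^*(x,y):=g(x,iy)$ satisfy*
$$u(g)=o(g)=\widetilde\alpha_g=\widetilde\alpha_{g^*}=\frac34+\frac1{2K},\tag{3}$$
$$u(g^*)=o(g^*)=\frac45.\tag{4}$$

For $K=12$ the two values are $19/24$ and $4/5$. The polynomial is written down in (2.1.3) below. Adding squares of new variables gives the following.

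**Corollary 1.** *For each $n\ge8$ there are real polynomials $f,f^*$ in $n$ variables, with isolated complex critical points and related by a complex linear change of coordinates, such that*
$$u(f)=\widetilde\alpha_f=\widetilde\alpha_{f^*}=\frac{19}{24}+\frac{n-8}2,\qquad u(f^*)=\frac45+\frac{n-8}2.$$
*In particular, the uniform index is not determined by the mixed Hodge structure on the vanishing cohomology, by the Bernstein–Sato polynomial, or by a complex resolution.*

**Remark 1.** It is well known that *individual* real exponents can exceed the complex ones; see [Va1], [Sa], [KS]. This happens when the complex locus responsible for $\widetilde\alpha_f$ has too few real points. A deformation may supply the missing points. For instance, the sublevel sets of $(x^2+y^2+z^2)^2$ have volume of order $\varepsilon^{3/4}$, but those of $(x^2+y^2+z^2-s)^2$ with $s>0$ have the complex rate $\varepsilon^{1/2}$. The content of (4) is that no real deformation of $g^*$ has such an effect.

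To control all deformations at once, we use the following invariant. Let $q:(\mathbb R^n,0)\to\mathbb R^k$ be a real analytic map germ. Its *stable threshold* $\sigma(q)\in[0,\infty]$ is the supremum of the numbers $\beta\ge0$ such that, for every real analytic germ $Q(x,\tau)$ with $\tau\in\mathbb R$ and $Q(x,0)=q(x)$, the function $|Q|^{-\beta}$ is integrable near $0\in\mathbb R^{n+1}$.

**Proposition 1.** *If $f$ is a real polynomial with $f(0)=0$ and an isolated complex critical point at $0$, then $u(f)\ge\min\{\sigma(f),1\}$. More precisely, for $\beta<\min\{\sigma(f),1\}$ and sufficiently small $U,S$, the left side of* (1) *is at most $C\lambda^{-\beta}\|\varphi\|_{C^n}$ for $\lambda\ge1$.*

Let $\mathcal J(f^c)$ be the multiplier ideal. It consists of the holomorphic germs $h$ for which $|h|^2|f|^{-2c}$ is integrable near $0\in\mathbb C^n$.

**Theorem 2.** *Let $f\neq0$ be a real analytic germ, and $c>0$. If $q_1,\dots,q_k$ are nonzero real analytic germs in $\mathcal J(f^c)$, then*
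$$\sigma(f)\ \ge\ \frac{cL}{L+1}\qquad\text{for every }\ 0<L<\sigma(q_1,\dots,q_k).\tag{5}$$

For $q=1$ this says that $\sigma(f)$ is at least the log canonical threshold $\operatorname{lct}(f)$. That is a real counterpart of the semicontinuity theorem of Demailly and Kollár [DK], from whom we borrow the use of the Ohsawa–Takegoshi theorem. To go beyond the complex threshold, we need a map $q$ whose real behavior is stably better than its complex behavior. Such maps come from the following.

**Proposition 2.** *Let $q_1,\dots,q_k$ be real quadratic forms on $\mathbb R^n$ such that $\sum\xi_jq_j$ is nondegenerate for every $\xi\in\mathbb R^k\setminus\{0\}$. Then $\sigma(q_1,\dots,q_k)\ge\min\{k,n/2\}$.*

Quaternionic multiplication $\mathbb R^8\to\mathbb R^4$ therefore has stable threshold at least $4$. Its complexification, however, vanishes on a variety of codimension $3$, namely the $2\times4$ matrices of rank at most one. The polynomial $g^*$ is built so that this variety governs its multiplier ideals.

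**Remark 2.** The ratio $u(g^*)/\widetilde\alpha_{g^*}$ tends to $16/15$ as $K\to\infty$. We do not determine the largest possible ratio, nor whether (2) can fail for $3\le n\le7$.

Section 1 contains the proofs of Propositions 1 and 2 and of Theorem 2. The two real forms are constructed in Section 2, where Theorem 1 and Corollary 1 are proved.

## 1. Stable thresholds

We first reduce uniform estimates to one-parameter analytic deformations, and then prove two lower bounds for the stable threshold.

**1.1. Volumes in semialgebraic families.** The volume of a semialgebraic set need not be a semialgebraic function of its parameters. In order to apply curve selection, we replace it by one that is. We refer to [BCR] for the basic facts on semialgebraic sets.

**Lemma 1.1.** *Let $A_t\subset[0,1]^n$ be a semialgebraic family of sets. There is a semialgebraic function $\nu(t)$ such that, for each $\eta>0$ and some $c_\eta>0$,*
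$$c_\eta\operatorname{vol}(A_t)^{1+\eta}\le\nu(t)\le\operatorname{vol}(A_t)\qquad(\forall\,t).\tag{1.1.1}$$

*Proof.* For $n=0$, let $\nu(t)$ be $0$ if $A_t$ is empty and $1$ otherwise. For $n\ge1$, regard $(t,x_1)$ as the parameter, and let $\nu'(t,x_1)$ be the function given by induction for the slices $A_{t,x_1}\subset[0,1]^{n-1}$.

Define $\nu(t)$ as the supremum of the products $\ell a$, where $a\ge0$ and $\ell$ is the length of an interval in $[0,1]$ on which $\nu'(t,\cdot)\ge a$. This function is semialgebraic by the Tarski–Seidenberg theorem. It is at most $\operatorname{vol}(A_t)$ by Fubini's theorem.

The set $\{x_1\in[0,1]:\nu'(t,x_1)\ge a\}$ has at most $N$ connected components, with $N$ independent of $t$ and $a$. So its measure is at most $N\nu(t)/a$. By induction, $\operatorname{vol}(A_{t,x_1})\ge\delta$ implies $\nu'(t,x_1)\ge c'_\eta\delta^{1+\eta}$. Hence
$$\operatorname{vol}(A_t)\le\int_0^\infty\min\Big\{1,\frac{N\nu(t)}{c'_\eta\delta^{1+\eta}}\Big\}\,d\delta=C_\eta\,\nu(t)^{1/(1+\eta)}.$$
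This proves Lemma 1.1.

**1.2. Proof of Proposition 1.** Let $m_1=1,m_2,\dots,m_\mu$ be monomials forming a basis of $\mathbb R\{x\}/(\partial f)$, and set
$$G(x,s):=f(x)+\sum_js_jm_j(x).$$
Choose a closed cube $B$ centered at $0$ that contains no other critical point of $f$. Put
$$V(s,\varepsilon):=\operatorname{vol}\{x\in B:|G(x,s)|\le\varepsilon\}.$$
Fix $0<\beta<\min\{\sigma(f),1\}$. We claim that there are a constant $C$ and a neighborhood $S_0$ of $0\in\mathbb R^\mu$ with
$$V(s,\varepsilon)\le C\varepsilon^\beta\qquad(s\in S_0,\ \varepsilon>0).\tag{1.2.1}$$

Suppose not. Then there are $s^{(j)}\to0$ and $\varepsilon_j>0$ with $V(s^{(j)},\varepsilon_j)\ge j\varepsilon_j^\beta$. Since $V$ is bounded, $\varepsilon_j\to0$. Take rational numbers $\beta',\beta''$ with
$$\beta<\beta'<\beta''<\min\{\sigma(f),1\}.$$
Let $\nu(s,\varepsilon)\le V(s,\varepsilon)$ be given by Lemma 1.1, after rescaling $B$. By (1.1.1) with $\beta(1+\eta)<\beta'$, the semialgebraic set
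$$\{(s,\varepsilon):\varepsilon>0,\ \nu(s,\varepsilon)\ge\varepsilon^{\beta'}\}$$
contains $(s^{(j)},\varepsilon_j)$ for large $j$. The curve selection lemma gives an analytic arc $(s(\tau),\varepsilon(\tau))$ which starts at $(0,0)$ and lies in this set for small $\tau>0$.

Let $e$ be the order of vanishing of $\varepsilon(\tau)$. Replacing $\tau$ by a power, we may assume $e(\beta''-\beta')\ge1$. For every small $\tau_0>0$ we then have
$$\int_0^{\tau_0}\!\!\int_B|G(x,s(\tau))|^{-\beta''}dx\,d\tau\ \ge\ \int_0^{\tau_0}\varepsilon(\tau)^{\beta'-\beta''}d\tau=\infty.$$
By compactness, the integrand fails to be integrable near some point $(x_0,0)$ with $x_0\in B$. This is impossible for $x_0=0$, because $\beta''<\sigma(f)$. It is also impossible for $x_0\ne0$, because $G(x,s(\tau))$ is a submersion there and $\beta''<1$. So (1.2.1) holds.

We now use the stationary set estimate [BGZZ, Thm. 1.1]. After an affine change of variables, it states that for a real polynomial $P$ and a box $R\subset\mathbb R^n$,
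$$\Big|\int_Re^{2\pi iP}dx\Big|\le C\sup_{a\in\mathbb R}\operatorname{vol}\{x\in R:a\le P(x)\le a+1\},\tag{1.2.2}$$
where $C$ depends only on $n$ and a bound for $\deg P$.

Choose a smaller cube $B'$ centered at $0$ and a smaller neighborhood $S'$ such that
$$s-(G(x,s),0,\dots,0)\in S_0\qquad\text{for all }(x,s)\in B'\times S'.$$
Since $m_1=1$, the bound (1.2.1) then applies around every value that $G(\cdot,s)$ takes on $B'$. So (1.2.2) gives
$$\Big|\int_Re^{i\lambda G(x,s)}dx\Big|\le C\lambda^{-\beta}$$
for all boxes $R\subset B'$ and all $s\in S'$. If $\varphi$ is supported in the interior of $B'$, then
$$\varphi(x)=(-1)^n\int_{x'\ge x}\partial_1\cdots\partial_n\varphi(x')\,dx',$$
with the inequality taken coordinatewise. Fubini's theorem now yields
$$\Big|\int e^{i\lambda G(x,s)}\varphi(x)\,dx\Big|\le C\lambda^{-\beta}\|\varphi\|_{C^n}\qquad(s\in S').\tag{1.2.3}$$

Finally, $G$ is a versal deformation of $f$ in the $C^\infty$ category; see [AGV, Vol. I, §8]. Thus any $C^\infty$ deformation of $f$ can be written near the origin as $F(x,t)=G(\psi(x,t),s(t))$, where $\psi$ and $s$ are smooth, $\psi(x,0)=x$ and $s(0)=0$. The substitutions $\psi(\cdot,t)$ change the $C^n$ norm of the amplitude by at most a bounded factor. So Proposition 1 follows from (1.2.3).

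**1.3. Proof of Theorem 2.** We need the following comparison of real and complex integrability. The argument is the usual one for real log canonical thresholds; see [Sa].

**Lemma 1.3.** *Let $H,F$ be nonzero real analytic germs at $0\in\mathbb R^N$, and $c>0$. If $|H|^2|F|^{-2c}$ is integrable near $0\in\mathbb C^N$, then $|H||F|^{-c}$ is integrable near $0\in\mathbb R^N$.*

*Proof.* By [Hi], there is a composition $\pi$ of blow-ups with smooth real analytic centers over a neighborhood of $0$ with the following property. Near each real point over $0$ there are real coordinates $w$ in which $H\circ\pi$, $F\circ\pi$ and the Jacobian of $\pi$ are units times monomials $w^a$, $w^b$ and $w^\kappa$.

The complexification of $\pi$ near such a point is injective outside a proper analytic subset. Complex integrability therefore gives $a_j+\kappa_j-cb_j>-1$ for all $j$. This is also the condition for real integrability at that point. Since $\pi$ is proper, Lemma 1.3 follows.

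Now let $F(x,\tau)$ be any real analytic germ with $F(x,0)=f(x)$. Extend it holomorphically to a small polydisc $\Omega\times\Delta\subset\mathbb C^n\times\mathbb C$ centered at $0$, chosen so that the $q_j$ are holomorphic on $\Omega$ and $\int_\Omega|q_j|^2|f|^{-2c}<\infty$.

We apply the Ohsawa–Takegoshi theorem [OT] to the hyperplane $\tau=0$ and the plurisubharmonic weight $2c\log|F|$. It gives holomorphic functions $Q_j$ on $\Omega\times\Delta$ with
$$Q_j(x,0)=q_j(x),\qquad\int_{\Omega\times\Delta}|Q_j|^2|F|^{-2c}<\infty.\tag{1.3.1}$$
As $F$ and $q_j$ are real, the function $\overline{Q_j(\bar x,\bar\tau)}$ also satisfies (1.3.1). Taking the mean of the two, we may assume that $Q_j$ is real on real points.

Set $Q=(Q_1,\dots,Q_k)$. By Lemma 1.3, $|Q||F|^{-c}$ is integrable near $0\in\mathbb R^{n+1}$. So is $|Q|^{-L}$, because $Q$ is a real analytic deformation of $q$ and $L<\sigma(q)$. With $\theta:=L/(L+1)$ we have
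$$|F|^{-c\theta}=\big(|Q||F|^{-c}\big)^{\theta}\,\big(|Q|^{-L}\big)^{1-\theta}.\tag{1.3.2}$$
By Hölder's inequality, $|F|^{-c\theta}$ is integrable near $0$. Since $F$ was arbitrary, Theorem 2 is proved.

**Corollary 1.3.** *For $f$ as in Proposition* 1, *we have $u(f)\ge\operatorname{lct}(f)$.*

Indeed, $1\in\mathcal J(f^c)$ for $c<\operatorname{lct}(f)$, and $\sigma(1)=\infty$. So $\sigma(f)\ge\operatorname{lct}(f)$ by Theorem 2. Since $\operatorname{lct}(f)\le1$, Proposition 1 applies.

**1.4. Proof of Proposition 2.** Let $Q(x,\tau)$ be a real analytic deformation of $q$. The sphere $S^{k-1}$ is compact. Hence the Hessian in $x$ of $\omega\cdot Q(x,\tau)$ is nondegenerate for all $\omega\in S^{k-1}$, $|x|\le r$ and $|\tau|\le r$, if $r$ is small.

Take $\varphi\ge0$ smooth, supported in $|x|<r$ and equal to $1$ near $0$. Near each $(x,\omega,\tau)$, either the gradient of the phase in $x$ is nonzero, or the Morse lemma with parameters applies. By a finite partition of unity and the stationary phase method,
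$$\Big|\int e^{i\xi\cdot Q(x,\tau)}\varphi(x)\,dx\Big|\le C(1+|\xi|)^{-n/2}\qquad(\xi\in\mathbb R^k,\ |\tau|\le r).\tag{1.4.1}$$

Choose a Schwartz function $\chi\ge0$ on $\mathbb R^k$ which is at least $1$ on the unit ball and has compactly supported Fourier transform. For $0<\delta<1/2$, Fourier inversion and (1.4.1) give
$$\int\chi(Q/\delta)\,\varphi\,dx\ \le\ C\delta^k\int_{|\xi|\le C/\delta}(1+|\xi|)^{-n/2}d\xi\ \le\ C\,\delta^{\min\{k,n/2\}}\log(1/\delta).$$
This bounds the volume of $\{x:|Q(x,\tau)|\le\delta\}$ near $0$, uniformly in $\tau$. Summing over dyadic $\delta$, we see that $|Q|^{-L}$ is integrable near $0$ for $L<\min\{k,n/2\}$. This proves Proposition 2.

**1.5. An upper bound for the decay.** The sharpness of our estimates will follow from a standard observation.

**Lemma 1.5.** *Let $0<a<1$. Suppose that for every neighborhood $U$ of $0$ there is $c_U>0$ with $\operatorname{vol}\{x\in U:|f(x)|\le\varepsilon\}\ge c_U\varepsilon^a$ for all small $\varepsilon$. Then $o(f)\le a$.*

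*Proof.* Otherwise there are $\beta\in(a,1)$ and an amplitude $\varphi\ge0$, equal to $1$ near $0$, such that $I(\lambda):=\int e^{i\lambda f}\varphi\,dx$ satisfies $|I(\lambda)|\le C|\lambda|^{-\beta}$ for all real $\lambda\neq0$. With $\chi$ as in 1.4 for $k=1$, we get
$$\int\chi(f/\varepsilon)\,\varphi\,dx\le C\varepsilon\int_{|\lambda|\le C/\varepsilon}|I(\lambda)|\,d\lambda\le C\varepsilon^\beta.$$
This contradicts the hypothesis.

## 2. Two real forms of one singularity

We now define $g$, estimate its multiplier ideals, and compute the indices of the two real forms.

**2.1. Construction.** Write $z=(z_1,\dots,z_8)=(x_1,\dots,x_4,y_1,\dots,y_4)$. The map
$$z\ \longmapsto\ \begin{pmatrix}x_1+y_1&x_2+y_2&x_3+y_3&x_4+y_4\\ -x_2+y_2&x_1-y_1&-x_4+y_4&x_3-y_3\end{pmatrix}\tag{2.1.1}$$
is a linear isomorphism onto the space of $2\times4$ matrices, both over $\mathbb R$ and over $\mathbb C$.

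Let $p_{jk}$ be the minor formed by the columns $j$ and $k$. Let $I\subset\mathbb C[z]$ be the ideal of these minors, and $\mathfrak m$ the ideal of the origin. Then $I$ is generated by
$$\begin{aligned}
P_1&:=\tfrac12(p_{14}-p_{23})=x_1x_3+x_2x_4-y_1y_3-y_2y_4,\\
P_2&:=\tfrac12(p_{13}+p_{24})=x_2x_3-x_1x_4-y_2y_3+y_1y_4,\\
P_3&:=\tfrac12(p_{14}+p_{23})=y_1x_3-y_2x_4-x_1y_3+x_2y_4,\\
P_4&:=\tfrac12(p_{13}-p_{24})=-y_2x_3-y_1x_4+x_2y_3+x_1y_4,\\
P_5&:=p_{12}=x_1^2+x_2^2-y_1^2-y_2^2,\\
P_6&:=p_{34}=x_3^2+x_4^2-y_3^2-y_4^2.
\end{aligned}\tag{2.1.2}$$
For an even integer $K\ge12$, set
$$g:=\sum_{l=1}^6\sum_{j=1}^8c_{lj}\,P_l^4z_j^2+\sum_{j=1}^8c_jz_j^K.\tag{2.1.3}$$
The coefficients are real and general, that is, they avoid a proper algebraic subset. Each $P_l$ is even or odd under $y\mapsto-y$. So $g$ is even in $y$, and $g^*(x,y)=g(x,iy)$ is real.

Let $\mathfrak a$ be the ideal generated by the $P_l^4z_j^2$ and the $z_j^K$. It vanishes only at the origin. By Bertini's theorem, $g^{-1}(0)\subset\mathbb C^8$ is smooth outside $0$, so $g$ has an isolated critical point there.

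Since $g$ is a general linear combination of generators of $\mathfrak a$, we have by [La, Prop. 9.2.28]
$$\mathcal J(g^c)=\mathcal J(\mathfrak a^c)\qquad(0<c<1).\tag{2.1.4}$$
The right side consists of the germs $h$ for which $|h|^2|\mathfrak a|^{-2c}$ is integrable near $0\in\mathbb C^8$, where we may take
$$|\mathfrak a|:=|P|^4|z|^2+|z|^K,\qquad P=(P_1,\dots,P_6).$$

**2.2. Multiplier ideals of $g$.** Put $\alpha:=\frac34+\frac1{2K}$. Note that $\alpha<\frac45$.

**Proposition 2.2.** *We have $I\subset\mathcal J(g^c)$ for all $0<c<1$, and $\operatorname{lct}(g)\ge\alpha$.*

*Proof.* The ideal $I$ defines the cone $W$ over the Segre variety $\mathbb P^1\times\mathbb P^3\subset\mathbb P^7$, which is smooth of codimension $3$. Blow up the origin of $\mathbb C^8$, and then the proper transform of $W$. This gives a smooth variety $Y$ with two exceptional divisors $E_0,E_1$ meeting transversally, and
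$$\mathfrak m\,\mathcal O_Y=\mathcal O_Y(-E_0),\qquad I\,\mathcal O_Y=\mathcal O_Y(-2E_0-E_1),\qquad K_{Y/\mathbb C^8}=7E_0+2E_1.$$
Hence, for real numbers $a$ and $b$,
$$|P|^{-2a}|z|^{-2b}\ \text{ is integrable near }0\in\mathbb C^8\quad\text{if}\quad a<3\ \text{ and }\ 2a+b<8.\tag{2.2.1}$$

For the first assertion, we use
$$|P|^2|\mathfrak a|^{-2c}\le|P|^{-2(4c-1)}|z|^{-4c}.$$
Here $a=4c-1<3$ and $2a+b=10c-2<8$. So (2.2.1) and (2.1.4) apply.

For the second assertion, write $c\in(0,\alpha)$ as $c'+c''$ with $0<c'<\frac34$ and $0<c''<\frac1{2K}$. Then
$$|\mathfrak a|^{c}\ge\big(|P|^4|z|^2\big)^{c'}|z|^{Kc''}.$$
Here $a=4c'<3$ and $2a+b=10c'+Kc''<8$. So $1\in\mathcal J(g^c)$, and Proposition 2.2 follows.

**2.3. Proof of Theorem 1.** We first treat $g$. By (2.1.1), its real variables range over all real $2\times4$ matrices. For small $\rho>0$ put $\delta:=\rho^{(K-6)/4}\le\rho$, and consider the matrices
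$$\begin{pmatrix}r&v_2&v_3&v_4\\ w&\frac{w}{r}v_2+t_2&\frac{w}{r}v_3+t_3&\frac{w}{r}v_4+t_4\end{pmatrix},\qquad\rho\le r\le2\rho,\quad|w|,|v_j|\le\rho,\quad|t_j|\le\delta.$$
They form a set whose volume is a constant times $\rho^5\delta^3=\rho^{K\alpha}$.

The entries of these matrices are $O(\rho)$. Their minors are $rt_j$ and $v_jt_k-v_kt_j$, which are $O(\rho\delta)$. So on this set
$$|g|\le C\big((\rho\delta)^4\rho^2+\rho^K\big)=2C\rho^K.$$
Lemma 1.5 gives $o(g)\le\alpha$. Together with Proposition 2.2 and Corollary 1.3, we obtain
$$\alpha\le\operatorname{lct}(g)\le u(g)\le o(g)\le\alpha.\tag{2.3.1}$$
One has $\operatorname{lct}(g)=\min\{\widetilde\alpha_g,1\}$; see [Ko, §§9–10]. Hence $\widetilde\alpha_g=\alpha$. The minimal exponent is invariant under complex changes of coordinates, so (3) is proved.

We now treat $g^*$. Substitute $iy$ for $y$ in $P_1,\dots,P_4$, and divide the last two results by $i$. This gives the real quadratic forms
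$$\begin{pmatrix}q_1\\q_2\\q_3\\q_4\end{pmatrix}=\begin{pmatrix}x_1&x_2&y_1&y_2\\ x_2&-x_1&y_2&-y_1\\ y_1&-y_2&-x_1&x_2\\ -y_2&-y_1&x_2&x_1\end{pmatrix}\begin{pmatrix}x_3\\x_4\\y_3\\y_4\end{pmatrix}.\tag{2.3.2}$$
Write this as $q=M(v)v'$, with $v=(x_1,x_2,y_1,y_2)$ and $v'=(x_3,x_4,y_3,y_4)$. Up to orthogonal changes of coordinates, it is the product of two quaternions.

The rows of $M(v)$ are mutually orthogonal and have length $|v|$. So for $\xi\in\mathbb R^4$,
$$\xi\cdot q=\langle M(v)^{T}\xi,\,v'\rangle,\qquad|M(v)^T\xi|=|v|\,|\xi|.$$
If $\xi\ne0$, then $\xi\cdot q$ is a nondegenerate pairing between $v$ and $v'$, and hence a nondegenerate quadratic form on $\mathbb R^8$. Proposition 2 gives $\sigma(q)\ge4$.

Multiplier ideals are compatible with the complex linear substitution $y\mapsto iy$. By Proposition 2.2, we thus have $q_1,\dots,q_4\in\mathcal J((g^*)^c)$ for every $0<c<1$. Letting $c\to1$ and $L\to4$ in Theorem 2, we get $\sigma(g^*)\ge\frac45$. By Proposition 1,
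$$u(g^*)\ge\tfrac45.\tag{2.3.3}$$

On the other hand, $|g^*|\le C|z|^{10}$ near $0$. So the set $\{|g^*|\le\varepsilon\}$ contains a ball about $0$ whose volume is a constant times $\varepsilon^{8/10}$. Lemma 1.5 gives $o(g^*)\le\frac45$. With (2.3.3) this proves (4), and the proof of Theorem 1 is complete.

**Remark 2.3.** We may choose $c_{lj}>0$ for $j\le4$ and $c_{lj}<0$ for $j\ge5$. Each $P_l(x,iy)$ is real or purely imaginary, and $P_5(x,iy)+P_6(x,iy)=|z|^2$. With this choice, $g^*$ is comparable to $|z|^{10}$ near $0$. So (2) fails even at a strict local minimum.

**2.4. Proof of Corollary 1.** Take $K=12$ and $k=n-8$. With $w\in\mathbb R^k$, set
$$f:=g(z)+|w|^2,\qquad f^*:=g^*(z)+|w|^2.$$
The minimal exponents increase by $k/2$, by the Thom–Sebastiani formula for the spectrum; see [AGV, Vol. II, Ch. 13].

Let $h$ be either $g$ or $g^*$. By the Morse lemma with parameters, any $C^\infty$ deformation of $h(z)+|w|^2$ takes the form $H(z,s)+|w|^2$ after a smooth change of $w$ depending on $(z,s)$. Here $H$ is a deformation of $h$.

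Stationary phase in $w$ produces the factor $\lambda^{-k/2}$ and an amplitude in $z$ whose $C^8$ norm is bounded uniformly in $s$ and $\lambda\ge1$. The arguments in 1.3 and 2.3 show that $\min\{\sigma(h),1\}\ge o(h)$. So the precise form of Proposition 1 gives
$$u(h+|w|^2)\ge o(h)+k/2.$$
Conversely, amplitudes of the form $\varphi(z)\varphi'(w)$ with $\varphi'(0)\ne0$ show that
$$o(h+|w|^2)\le o(h)+k/2.$$
Since $u\le o$, both are equalities. Corollary 1 now follows from Theorem 1.
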